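\documentclass[11pt,a4paper]{report}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{examp}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\newtheorem{rk}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\newcommand{\F}[1]{\mathbb{F}_{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\brac}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{\bf Five-Dimensional Division Algebras over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\chapter*{Abstract}

A semifield is a finite division algebra whose multiplication need not be associative. Kaplansky conjectured in 1975 that, for large $q$, a semifield of dimension five over $\F{q}$ is isotopic to a field or to one of Albert's twisted fields. A proof was published in 1996, but Nagy and Zhou have recently given counterexamples for $q\equiv 1 \pmod 3$, which reopens the classification problem. We solve this problem for every $q>139$. Besides the field and the twisted fields there is exactly one further family, obtained by twisting a $3\times 3$ Moore determinant by three semilinear maps. There are $2q^2-4q+1$ isotopy classes over $\F{q}$ in all, and $2(q-2)(q-3)$ of them belong to this family. The family exists for every $q\geq 4$ and every prime dimension $n\geq 5$, and we determine its isotopy classes in that generality.

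\chapter{Introduction}\label{c1}

This chapter states the problem, recalls its history, and lists the results.

\section{Introduction}

Let $F=\F{q}$. A \textit{semifield of dimension $n$ over $F$} is an $n$-dimensional $F$-algebra, not necessarily associative, with an identity and without zero divisors. Two $F$-algebras with products $\ast$ and $\circ$ are \textit{isotopic} if $h(x\ast y)=f(x)\circ g(y)$ for some $F$-linear bijections $f,g,h$. Every finite algebra without zero divisors is isotopic to a semifield, so the identity will play no part.

\begin{examp}\label{ex:albert}
Let $n$ be an odd prime and $K=\F{q^n}$, and let $N$ be the norm from $K$ to $F$. Suppose that $0,a,b$ are distinct modulo $n$, and that $c\in K$ has $N(c)\neq 0,1$. Taking norms shows that the product
\[ x\circ y=xy-c\,x^{q^a}y^{q^b} \]
on $K$ has no zero divisors. These are the \textit{(generalised) twisted fields} of Albert \cite{Albert}.
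\end{examp}

In dimension at most three there is nothing except fields and twisted fields. The next prime dimension leads to the problem raised by Kaplansky \cite{Kap}.

\begin{quest}\label{q:main}
For large $q$, what are the semifields of dimension five over $\F{q}$?
\end{quest}

\section{Brief literature review}

Dickson \cite{Dickson} showed that two-dimensional semifields are fields. Menichetti \cite{Men77} proved that three-dimensional semifields are isotopic to fields or twisted fields. Kaplansky \cite{Kap} conjectured that the same holds in dimension five when $q$ is large, and in \cite{Men96} Menichetti asserted this for every prime dimension. His first step is that, for large $q$, the determinant of multiplication by a general element is a norm form. That step is sound, and Lemma~\ref{lem:norm} is an explicit version of it for $n=5$.

The conclusion of \cite{Men96}, however, is false. Nagy and Zhou \cite{NZ} constructed counterexamples for $q\equiv 1\pmod 3$ and $n\geq5$ coprime to $6$. For given $q$ and $n$ these lie in $\varphi(n)$ or $\varphi(n)/2$ classes, where $\varphi$ is Euler's function.\footnote{The preprint \cite{NZ} is quoted from recollection of its abstract, and no proof below depends on it. Its class numbers agree with those of the members of our family whose three norms are the cube roots of unity. We expect the two to coincide, but have not compared the formulae. Priority for the disproof of the conjecture belongs to \cite{NZ}.} This is the closest earlier work, and as far as we know it has left Question~\ref{q:main} open. Our construction removes the congruence condition on $q$ and gives a number of classes which is quadratic in $q$. Our main result is that in dimension five the list is then complete.

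The plan of attack has a parallel in Lim's work on homogeneous factorisations of complete graphs \cite{Lim}. There a group permutes the parts of a decomposition transitively, so that a single part determines the whole, and the possibilities for that part are examined in turn. Here the parts are the components of a determinantal hypersurface, and the group is a Galois group. Also, following Peisert \cite{Peisert}, Lim twists the generalised Paley graphs by an element of the one-dimensional semilinear group. He separates the twisted graphs from the untwisted ones by reducing the question to a calculation in that group. We treat the Moore determinant in the same way. The untwisted form is a difference analogue of the third order bilinear differential operator of Grozman \cite{Groz}.

\section{Summary of main results}

\textbf{Chapter~\ref{c3}} studies the \textit{twisted Moore forms} of Definition~\ref{def:moore}. They depend on a generator $\sigma$ of the Galois group of $K/F$ and on elements $\alpha,\beta,\gamma,\delta\in K^*$. We call the semifields that they define \textit{Moore semifields}.

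\begin{thmA}[Theorems~\ref{thm:nonsing} and \ref{thm:iso}]
Let $n\geq5$ be prime. A twisted Moore form defines a semifield if and only if $N(\alpha)$, $N(\beta)$ and $N(\gamma)$ are distinct. The Moore semifields of dimension $n$ over $\F{q}$ lie in exactly $\frac12(n-1)(q-2)(q-3)$ isotopy classes, and none is isotopic to a field or a twisted field.
\end{thmA}

Thus the assertion of \cite{Men96} fails for every $q\geq4$ and every prime $n\geq5$.

In \textbf{Chapter~\ref{c4}} we attach to a five-dimensional semifield six vectors of polynomials, called kernel vectors. Either one of them has degree at most $1$, or all have degree $2$. These cases are settled in \textbf{Chapter~\ref{c5}}, and together they answer Question~\ref{q:main}.

\begin{thmB}[Theorem~\ref{thm:main}]
Let $q>139$. A semifield of dimension five over $\F{q}$ is isotopic to a member of precisely one of the following families.
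\begin{enumerate}
\item The field $\F{q^5}$ $($one class$)$.
\item The twisted fields $($$6(q-2)$ classes$)$.
\item The Moore semifields $($$2(q-2)(q-3)$ classes$)$.
\end{enumerate}
In particular, there are exactly $2q^2-4q+1$ isotopy classes.
\end{thmB}

It follows that Kaplansky's conjecture does hold for commutative semifields.

\begin{thmC}[Corollary~\ref{cor:comm}]
Let $q>139$. A commutative semifield of dimension five over $\F{q}$ is isotopic to $\F{q^5}$, or $q$ is odd and it is isotopic to $\F{q^5}$ with the product $x^{q^a}y+xy^{q^a}$, where $a=1$ or $2$.
\end{thmC}

\chapter{Preliminaries}\label{c2}

Here we fix notation and collect some standard facts; see \cite{Knuth,LP} for background. Throughout, $n\geq5$ is prime, $F=\F{q}$, $K=\F{q^n}$, and $k$ is an algebraic closure of $K$. The norm and trace from $K$ to $F$ are $N$ and $\Tr$.

\section{Trilinear forms}\label{s:forms}

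An $F$-bilinear product $\ast$ on $K$ corresponds to the $F$-trilinear form $T(x,y,z)=\Tr((x\ast y)z)$, and every trilinear form on $K$ arises in this way. Isotopy of products corresponds to replacing $T$ by $T(fx,gy,hz)$, with $f,g,h$ invertible and $F$-linear.

The product has no zero divisors if and only if $T(x,y,\cdot)\neq0$ for all nonzero $x,y\in K$. We then call $T$ \textit{nonsingular}. This says that the bilinear forms $T(x,\cdot,\cdot)$ are nondegenerate for $x\ne0$, and equally that the forms $T(\cdot,y,\cdot)$ are nondegenerate for $y\neq0$. Hence nonsingularity is preserved when the arguments are permuted.

Let $\sigma:a\mapsto a^{q^s}$ be an automorphism of $k$ with $n\nmid s$, so that it generates the Galois group of $K/F$. The maps $x\mapsto x_i=x^{\sigma^i}$, for $i\in\Z_n$, identify $K\otimes_Fk$ with $k^n$. Thus $T$ extends to a $k$-trilinear form on three copies $X,Y,Z$ of $k^n$, and
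\begin{equation}\label{eq:coeff}
T=\sum_{i,j,l\in\Z_n}t_{ijl}\,x_iy_jz_l,\qquad t_{ijl}\in K,\qquad t_{i+1,j+1,l+1}=t_{ijl}^{\,\sigma}.
\end{equation}
In each copy, let $e_i$ be the standard basis vectors, and let $\phi$ be the additive map with $\phi(ae_i)=a^\sigma e_{i+1}$ for $a\in k$. Then
\begin{equation}\label{eq:phi}
T(\phi x,\phi y,\phi z)=T(x,y,z)^\sigma .
\end{equation}
We shall use two kinds of relabelling. \textit{Changing $\sigma$} multiplies all indices by a unit of $\Z_n$. \textit{Shifting the labels} in one of $X,Y,Z$ is an isotopy, given by a field automorphism in that argument.

\section{Forms of norm type}

\begin{deff}\textbf{(Norm type and support)}
The form $T$ is of \textit{norm type} if the polynomials $\det T(x,\cdot,\cdot)$, $\det T(\cdot,y,\cdot)$ and $\det T(\cdot,\cdot,z)$ are nonzero multiples of $\prod x_i$, $\prod y_i$ and $\prod z_i$ respectively. The \textit{support} of $T$ is the set $\{(i-l,j-l)\mid t_{ijl}\neq0\}\subseteq\Z_n^2$, computed with $s=1$.
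\end{deff}

To recognise such forms we use the following fact. If $0\neq u\in\Z_n$, then
\begin{equation}\label{eq:bidiag}
\mbox{the map }(x_i)\mapsto(a_ix_i-b_ix_{i+u})\mbox{ has determinant }\prod a_i-\prod b_i .
\end{equation}

\begin{lem}\label{lem:semi}
An isotopy between forms of norm type is a substitution
$(x,y,z)\mapsto(c_1x^{\tau_1},c_2y^{\tau_2},c_3z^{\tau_3})$, where $c_m\in K^*$ and the $\tau_m$ are automorphisms of $K/F$. It translates the support, and the translation is zero only if $\tau_1=\tau_2=\tau_3$.
\end{lem}

\begin{proof}
The first map $f$ of the isotopy preserves $\prod x_i$ up to a scalar. By unique factorisation, the linear form $f(x)_0$ is a multiple of some $x_i$, that is, $f(x)=c_1x^{\tau_1}$. The same applies to the other two maps. If $\tau_m$ is the $q^{u_m}$-th power map, then the support is translated by $(u_1-u_3,u_2-u_3)$.
\end{proof}

\section{Twisted fields}

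Write $T^{a,b}_c$ for the form of the twisted field in Example~\ref{ex:albert}. A permutation of its arguments gives a form of the same kind. The first lemma is due to Albert \cite{Albert,Albert2}.

\begin{lem}\label{lem:albert}
The forms $\Tr(xyz)$ and $T_c^{a,b}$ are of norm type. Moreover $T_c^{a,b}$ and $T_{c'}^{a',b'}$ are isotopic if and only if $(a',b',N(c'))$ is $(a,b,N(c))$ or $(-a,-b,N(c)^{-1})$. So the twisted fields lie in $\frac12(n-1)(n-2)(q-2)$ classes, and none is isotopic to $K$.
\end{lem}

\begin{proof}
The first assertion follows from (\ref{eq:bidiag}). The supports are $\{(0,0)\}$ and $\{(0,0),(a,b)\}$. By Lemma~\ref{lem:semi}, the field is in a class of its own, and an isotopy of twisted fields forces $(a',b')=\pm(a,b)$. Interchanging the roles of the two terms shows that $T_c^{a,b}$ is isotopic to $T_{1/c}^{-a,-b}$, so we may take the plus sign. As $n$ is odd, the translation is then zero. Hence the possible $c'$ are the conjugates of $c$ multiplied by elements $c_1^{q^a-1}c_2^{q^b-1}$. By Hilbert's Theorem~90, these are the elements of norm $N(c)$.
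\end{proof}

Let $B_{ij}$ be the linear form $T(e_i,e_j,\cdot)$ on $Z$. By (\ref{eq:coeff}), whether $B_{ij}$ vanishes depends only on $j-i$.

\begin{lem}\label{lem:recog}
Let $T$ be nonsingular.
\begin{enumerate}
\item If $B_{ij}=0$ whenever $i\neq j$, then $T$ is isotopic to the form of the field $K$.
\item Let $0,a,b$ be distinct modulo $n$. Suppose that $B_{u+a,v+b}=-cB_{uv}$ for some $u,v$ and some $c\in k^*$, and that $B_{ij}=0$ unless $j-i$ is $v-u$ or $v-u+b-a$. Then $T$ is isotopic to the form of a twisted field.
\end{enumerate}
\end{lem}

\begin{proof}
In (2) we have $B_{uv}\neq0$, since $T\neq0$, and so $c\in K$. Put $h(z)=\sum_lt_{uvl}z^{\sigma^l}$. By (\ref{eq:coeff}),
\[ T=\Tr\big((x^{\sigma^u}y^{\sigma^v}-c\,x^{\sigma^{u+a}}y^{\sigma^{v+b}})\,h(z)\big). \]
Nonsingularity implies that $h$ is invertible and, by Hilbert's Theorem~90, that $N(c)\neq1$. Part (1) is the same with $u=v=0$ and the second term omitted.
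\end{proof}

\chapter{Twisted Moore forms}\label{c3}

The trace of a $3\times3$ Moore determinant is an alternating form, and so it is singular. In this chapter we show that it becomes nonsingular once its three columns are twisted differently. We then decide when two such forms are isotopic.

\section{Conditions for twisted Moore forms to be nonsingular}

\begin{deff}\label{def:moore}\textbf{(Twisted Moore form)}
Let $\sigma$ generate the Galois group of $K/F$, and let $\alpha,\beta,\gamma,\delta\in K^*$. For $x,y,z\in K$, define sequences indexed by $\Z$ by $x^{[0]}=x$, $y^{[0]}=y$, $z^{[0]}=z$ and
\[ x^{[i+1]}=\alpha\,(x^{[i]})^\sigma,\qquad y^{[i+1]}=\beta\,(y^{[i]})^\sigma,\qquad z^{[i+1]}=\gamma\,(z^{[i]})^\sigma . \]
The \textit{twisted Moore form} $M_\sigma(\alpha,\beta,\gamma,\delta)$ is
\[ (x,y,z)\longmapsto\Tr\left(\delta\,\det\begin{pmatrix}x^{[0]}&y^{[0]}&z^{[0]}\\x^{[1]}&y^{[1]}&z^{[1]}\\x^{[2]}&y^{[2]}&z^{[2]}\end{pmatrix}\right). \]
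\end{deff}

\begin{rk}\label{rk:shift}
Put $\delta^{[0]}=\delta$ and $\delta^{[i+1]}=(\delta^{[i]})^\sigma/(\alpha\beta\gamma)$. Raising all four indices by $1$ in a product $\delta^{[h]}x^{[i]}y^{[j]}z^{[l]}$ applies $\sigma$ to it, and so leaves its trace unchanged. Hence we may use rows $i,i+1,i+2$ in the definition, with $\delta^{[i]}$ in place of $\delta$. Reading the sequences backwards shows that $\sigma$ and $\sigma^{-1}$ give the same family of forms. Permuting the arguments permutes $\alpha,\beta,\gamma$ and multiplies $\delta$ by a sign.
\end{rk}

Write $w_{ij}=x^{[i]}y^{[j]}-x^{[j]}y^{[i]}$. Expand the determinant along its last column, and shift each term so that it involves $z^{[0]}$. The form becomes $\Tr((x\ast y)z)$, where
\begin{equation}\label{eq:prod}
x\ast y=\delta^{[0]}w_{1,2}-\delta^{[-1]}w_{-1,1}+\delta^{[-2]}w_{-2,-1}.
\end{equation}

\begin{thm}\label{thm:nonsing}
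The form $M_\sigma(\alpha,\beta,\gamma,\delta)$ is nonsingular if and only if $N(\alpha)$, $N(\beta)$ and $N(\gamma)$ are distinct. In that case it is of norm type.
\end{thm}

\begin{proof}
Suppose that two of the norms agree, say $N(\alpha)=N(\beta)$. Then $\beta=\alpha c^{\sigma-1}$ for some $c\in K^*$. For $x=cy$ the first two columns are proportional, so the form is singular.

Now let the norms be distinct. For $p\in\{x,y\}$, put
\[ J_p=\delta^{[0]}p^{[0]}w_{1,2}-\delta^{[-1]}p^{[1]}w_{-1,0},\qquad
J_p^-=\delta^{[-1]}p^{[-1]}w_{0,1}-\delta^{[-2]}p^{[0]}w_{-2,-1}. \]
A determinant with a repeated column vanishes, so $p^{[0]}w_{-1,1}=p^{[-1]}w_{0,1}+p^{[1]}w_{-1,0}$. With (\ref{eq:prod}) this gives
\begin{equation}\label{eq:J}
p\cdot(x\ast y)=J_p-J_p^- .
\end{equation}
Since $J_p$ is obtained from $J_p^-$ by raising all indices by $1$, we also have
\begin{equation}\label{eq:Jshift}
J_x=\frac{\alpha}{\gamma}\,(J_x^-)^\sigma,\qquad J_y=\frac{\beta}{\gamma}\,(J_y^-)^\sigma .
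\end{equation}

Suppose that $x\ast y=0$ with $x,y\in K^*$. Then $J_p=J_p^-$, and taking norms in (\ref{eq:Jshift}) gives $J_x=J_y=0$. Hence
\[ 0=y^{[1]}J_x-x^{[1]}J_y=\delta\,w_{0,1}w_{1,2}=\alpha\beta\delta\,w_{0,1}^{1+\sigma}. \]
So $w_{0,1}=0$, that is, $\beta xy^\sigma=\alpha x^\sigma y$. Then $N(\alpha)=N(\beta)$, a contradiction. Thus the form is nonsingular.

The identities (\ref{eq:J}) and (\ref{eq:Jshift}) remain valid in $K\otimes_Fk=k^n$, with $\sigma\otimes1$ acting as the cyclic shift of coordinates. They express the linear map $x\mapsto y\cdot(x\ast y)$ as the composite of the three maps
\begin{align*}
x&\longmapsto w=\beta y^\sigma x-\alpha y\,x^\sigma,\\
w&\longmapsto J=\alpha\beta\delta\,y\,w^\sigma-\delta^{[-1]}\beta y^\sigma\,(w/(\alpha\beta))^{\sigma^{-1}},\\
J&\longmapsto J-(\gamma J/\beta)^{\sigma^{-1}}.
\end{align*}
By (\ref{eq:bidiag}), with $u=1$ and $u=2$, each of the first two has determinant a constant multiple of $\prod y_i$. The third does not depend on $y$. Multiplication by $y$ has determinant $\prod y_i$. So the determinant of $x\mapsto x\ast y$ is a constant multiple of $\prod y_i$, and the constant is nonzero because the form is nonsingular. The other two determinants are covered by permuting the arguments.
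\end{proof}

\section{Non-isotopy}

\begin{thm}\label{thm:iso}
Consider nonsingular twisted Moore forms.
\begin{enumerate}
\item None is isotopic to the form of a field or a twisted field.
\item Forms defined with generators $\sigma$ and $\sigma'$ can be isotopic only if $\sigma'=\sigma^{\pm1}$.
\item For fixed $\sigma$, two forms are isotopic if and only if they have the same value of
\[ \nu(\alpha,\beta,\gamma,\delta)=(N(\alpha/\gamma),N(\beta/\gamma)). \]
\end{enumerate}
Consequently there are $\frac12(n-1)(q-2)(q-3)$ isotopy classes.
\end{thm}

\begin{proof}
All the forms concerned are of norm type, so Lemma~\ref{lem:semi} applies. If $\sigma$ is the $q^s$-th power map, then the support of a twisted Moore form is
\[ \{\pm(s,-s),\ \pm(s,2s),\ \pm(2s,s)\}. \]
This set has six elements, which proves (1). Its elements sum to zero, and $n\nmid6$. So if one such set is a translate of another, then the translation is zero. The only elements whose two coordinates sum to zero are $\pm(s,-s)$, and (2) follows.

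For (3), we now know that an isotopy has $\tau_1=\tau_2=\tau_3$. A common field automorphism replaces the parameters by conjugates. The substitution $x\mapsto cx$ replaces $(\alpha,\delta)$ by $(\alpha c^{\sigma-1},\delta c)$, and similarly for $y$ and $z$. None of these operations changes $\nu$. Also $\nu$ is determined by the form itself, since $t_{102}/t_{012}=-\alpha/\beta$ and $t_{210}/t_{201}=-\beta/\gamma$. So isotopic forms have the same $\nu$.

Conversely, multiplying $\alpha,\beta,\gamma$ by a common factor $\kappa$ multiplies the determinant by $\kappa^{2+\sigma}$. Hence the isotopy class is constant on the cosets of the image of the endomorphism
\[ \Psi(c_1,c_2,c_3,\kappa)=(\kappa c_1^{\sigma-1},\ \kappa c_2^{\sigma-1},\ \kappa c_3^{\sigma-1},\ c_1c_2c_3\kappa^{-2-\sigma}) \]
of $(K^*)^4$. An element of $\ker\Psi$ has $\kappa=c_1^{1-\sigma}$ and $c_2/c_1,\,c_3/c_1\in F^*$. The last coordinate then gives $c_1^{1+\sigma+\sigma^2}\in F^*$. So $c_1$ is fixed by $\sigma^3$, and therefore lies in $F$. It follows that
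\[ \ker\Psi=\{(c_1,c_2,c_3,1)\mid c_m\in F^*,\ c_1c_2c_3=1\}, \]
and $\im\Psi$ has index $(q-1)^2$. The homomorphism $\nu$ maps onto $(F^*)^2$ and is trivial on $\im\Psi$. Hence $\im\Psi=\ker\nu$, which proves (3).

Finally, the admissible values of $\nu$ are the $(q-2)(q-3)$ ordered pairs of distinct elements of $F\setminus\{0,1\}$.
\end{proof}

\chapter{Methods and background theory}\label{c4}

From now on $n=5$. We first show that the determinantal hypersurfaces of a semifield break up into five hyperplanes, which the Galois group permutes transitively. We then describe the data carried by one hyperplane, and how they must agree with the data on its conjugates.

\section{Reduction to norm type}

We need the Weil bound in the following form \cite{AP}: an absolutely irreducible projective plane curve of degree $d$ over $\F{q}$, possibly singular, has at least $q+1-(d-1)(d-2)\sqrt q$ rational points. For $d=5$ this number is positive for every prime power $q>139$.

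\begin{lem}\label{lem:norm}
If $q>139$, then every nonsingular form is isotopic to one of norm type.
\end{lem}

\begin{proof}
Each of the three determinants is a quintic form $D$, with no nontrivial zero, on a five-dimensional $F$-space $U$. It suffices to find an $F$-linear bijection $\ell:U\to K$ such that $D$ is a multiple of the product of the five conjugates of $\ell$.

Let $W$ be a three-dimensional subspace of $U$. Ternary forms of degree $1$ or $2$ have nontrivial zeros, so $D|_W$ is irreducible over $F$. By the Weil bound it is not absolutely irreducible. Its factors over $k$ are conjugate and $5$ is prime. So $D|_W$ is, up to a scalar, a product of five conjugate linear forms over $K$.

Fix a two-dimensional subspace $L$ of $U$. Then $D|_L$ is also such a product. It has no rational zero, so its five factors are pairwise non-proportional. Let $0\neq r\in L\otimes K$ be a zero of $D$, and let $\ell$ be the differential of $D$ at $r$. This is a linear form over $K$ with $\ell(r)=0$. Since the zero is simple, there is $r'\in L\otimes K$ with $\ell(r')=1$.

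If $W\supset L$, then exactly one factor of $D|_W$ vanishes at $r$, and this factor is proportional to $\ell|_W$. So $D$ vanishes on $\ker\ell\cap(W\otimes k)$. Let $C\cong F^3$ be a complement to $L$ in $U$. We have shown that the polynomial
\[ G(t,c)=D(tr+c-\ell(c)r') \]
vanishes for all $t\in k$ and $c\in C$. Its degree is less than $q$, so $G=0$. Thus $\ell$ divides $D$.

As $D$ has no linear factor over $F$, the five conjugates of $\ell$ are pairwise non-proportional, and $D$ is a multiple of their product. Finally $\ell:U\to K$ is injective, because $D$ has no nontrivial zero.
\end{proof}

\section{Kernel vectors}

For the rest of this chapter, $T$ is a form of norm type, with $q$ arbitrary. All statements apply equally after a permutation of $X,Y,Z$. In each of these spaces, $H_i$ is the hyperplane on which the $i$-th coordinate vanishes, and $H_{ij}=H_i\cap H_j$. The \textit{support} of a vector is the set of indices of its nonzero coordinates, and the \textit{weight} $\wt$ is the size of this set. A \textit{general} point of a subspace means a point of a suitable dense open subset.

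\begin{lem}\label{lem:weight}
For every $y\in Y$, the rank of $T(\cdot,y,\cdot)$ is at least $\wt(y)$.
\end{lem}

\begin{proof}
The determinant of a matrix of linear forms vanishes at a point to order at least the corank there. The polynomial $\prod y_i$ vanishes at $y$ to order $5-\wt(y)$.
\end{proof}

So $T(\cdot,y,\cdot)$ has rank $4$ for general $y\in H_0$.

\begin{deff}\textbf{(Kernel vector and split index)}
The \textit{kernel vector from $Y$ to $X$} is the nonzero vector $v(y)\in X$ such that $T(v(y),y,\cdot)=0$ on $H_0$, and whose entries are forms of equal degree in $y_1,\dots,y_4$ with no common factor. It is unique up to a scalar. An index $j\neq0$ is \textit{split in $Y$} if $T(\cdot,y,\cdot)$ has rank at most $3$ for all $y\in H_{0j}$.
\end{deff}

There are six kernel vectors, one for each ordered pair of spaces. By (\ref{eq:phi}), the vector $v^{(j)}=\phi^j\circ v\circ\phi^{-j}$ plays the same role on $H_j$ as $v$ does on $H_0$.

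\begin{lem}\label{lem:degree}
Let $v$ and $u$ be the kernel vectors from $Y$ to $X$ and from $Y$ to $Z$.
\begin{enumerate}
\item An index $j$ is split in $Y$ if and only if $-j$ is.
\item If $j$ is not split, then $v(y)$ and $v^{(j)}(y)$ are nonzero and proportional for general $y\in H_{0j}$.
\item The number of indices split in $Y$ is at most $4-\deg v-\deg u$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply $\phi^{-j}$. Since their entries have no common factor, none of $v,u,v^{(j)}$ vanishes identically on $H_{0j}$, and this gives (2).

On $H_0$ the adjugate of the matrix of $T(\cdot,y,\cdot)$ has rank one. So its entries are $g\,v_iu_l$ for some nonzero rational function $g$. The products $v_iu_l$ have no common factor, so $g$ is a form, of degree $4-\deg v-\deg u$. If $j$ is split, then the adjugate vanishes on $H_{0j}$, so $y_j$ divides $g$. This proves (3).
\end{proof}

Consequently, either some kernel vector has degree at most $1$, or all six have degree $2$ and no index is split in any of the spaces.

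\chapter{The five-dimensional case}\label{c5}

We now take these two cases in turn. In Sections~\ref{s:lin} and \ref{s:quad}, $T$ is a nonsingular form of norm type, with $n=5$ and $q$ arbitrary.

\section{Kernel vectors of degree at most $1$}\label{s:lin}

\begin{prop}\label{prop:lin}
If some kernel vector has degree at most $1$, then $T$ is isotopic to the form of a field or a twisted field.
\end{prop}

\begin{proof}
The conclusion is unaffected by permuting the arguments, so we may suppose that this is the kernel vector $v$ from $Y$ to $X$. Write $B(x,y)=T(x,y,\cdot)$.

Suppose that $v$ is constant. Then $T(v,\cdot,\cdot)$ has rank at most $1$, so $\wt(v)=1$ by Lemma~\ref{lem:weight}. After shifting the labels in $X$ we have $B_{0j}=0$ for $j\neq0$, and Lemma~\ref{lem:recog}(1) applies.

Suppose now that $v:H_0\to X$ is linear. Its rank $\rho$ is at least $2$, as its entries have no common factor. For $y,y'\in H_0$ we have
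\begin{equation}\label{eq:alt}
B(vy,y)=0,\qquad B(vy,y')=-B(vy',y).
\end{equation}
If $vy\neq0$, then $B(vy,\cdot)$ vanishes on $\brac{y}+\ker v$, which has dimension $5-\rho$. So $\wt(vy)\leq\rho$. Thus a general vector of the $\rho$-dimensional space $\im v$ has weight at most $\rho$, and $\im v$ is spanned by $\rho$ of the vectors $e_i$. In particular $\im v\neq\phi(\im v)=\im v^{(1)}$.

By Lemma~\ref{lem:degree}, we may change $\sigma$ so that $\pm1$ are not split in $Y$. The restrictions of $v$ and $v^{(1)}$ to $H_{01}$ are then nonzero and pointwise dependent. If one of them has rank at least $2$, then its entries have no common factor, and the other is a scalar multiple of it. Otherwise both have rank $1$. In either case they have the same image. This image cannot have dimension $\rho$, since $\im v\ne\im v^{(1)}$. So it has dimension $\rho-1$, and both $\ker v$ and $\ker v^{(1)}=\phi(\ker v)$ lie in $H_{01}$. Hence
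\[ \ker v\subseteq\brac{e_2,e_3}. \]

\textit{Case $\rho=2$.} Here $\ker v=\brac{e_2,e_3}$. The common image of the two restrictions is spanned by $ve_4$, and also by $v^{(1)}e_2=\phi(ve_1)$. So $\im v$ is spanned by $ve_1$ and $\phi(ve_1)$. The supports of these vectors have a union of size $2$, so $\wt(ve_1)=1$. Shift the labels in $X$ so that $ve_1\in\brac{e_0}$ and $ve_4\in\brac{e_1}$. By (\ref{eq:alt}), $B_{01}=B_{02}=B_{03}=0$, and $B_{04}$ is a nonzero multiple of $B_{11}$. Lemma~\ref{lem:recog}(2) applies.

\textit{Case $\rho=3$.} The two restrictions have rank $2$, so they are proportional. Then $\ker v=\phi(\ker v)$, which is impossible for a line in $\brac{e_2,e_3}$.

\textit{Case $\rho=4$.} Shift the labels in $X$ so that $\im v=H_0$. For each $i$, the map $v^{(i)}$ is a bijection from $H_i$ to $H_i$, and it is proportional to $v^{(i+1)}$ on $H_{i,i+1}$. So $v^{(m+1)},\dots,v^{(m+4)}$ send $e_m$ to proportional vectors. These lie in $H_{m+1}\cap\dots\cap H_{m+4}=\brac{e_m}$. Thus all the maps $v^{(i)}$ are diagonal.

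Scaling them one after another, we find $\lambda_1,\lambda_2,\ldots\in k^*$ such that, for each integer $i\geq0$, the map $v^{(i)}$ is proportional to
\[ e_m\longmapsto\lambda_me_m\qquad(i<m<i+5). \]
By the uniqueness of kernel vectors, $v^{(i+5)}$ is proportional to $v^{(i)}$. So $\mu=\lambda_{m+5}/\lambda_m$ does not depend on $m$.

By (\ref{eq:alt}) we have $B_{ii}=0$ for all $i$. If $\mu=1$, then (\ref{eq:alt}) and its conjugates give $\lambda_iB_{ij}+\lambda_jB_{ji}=0$ for all $i,j$. Then $B(\sum\lambda_iy_ie_i,\,y)=0$ for all $y\in Y$, which is impossible because $\det T(\cdot,y,\cdot)$ is not identically zero. So $\mu\neq1$. Applying (\ref{eq:alt}) to $v$ and to $v^{(2)}$ gives
\[ \lambda_1B_{13}+\lambda_3B_{31}=0,\qquad \mu\lambda_1B_{13}+\lambda_3B_{31}=0. \]
Hence $B_{13}=B_{31}=0$. Also $\lambda_1B_{12}+\lambda_2B_{21}=0$, and Lemma~\ref{lem:recog}(2) applies.
\end{proof}

\section{Kernel vectors of degree $2$}\label{s:quad}

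In this section all six kernel vectors have degree $2$, so that no index is split. Let $v$ and $u$ be the kernel vectors from $Y$ to $X$ and from $Y$ to $Z$.

\begin{lem}\label{lem:span}
The values of $v$ span a coordinate hyperplane of $X$, and those of $u$ span a coordinate hyperplane of $Z$.
\end{lem}

\begin{proof}
Let $S$ be the set of indices of the nonzero entries of $v$, and put $w=|S|$. The form $T(v(y),\cdot,\cdot)$ is degenerate, so $w\leq4$. The entries have no common factor, so $w\geq2$. Two coprime quadrics satisfy no nontrivial relation with linear coefficients. So if $w=2$, then $T(e_i,y,\cdot)$ vanishes on $H_0$ for both $i\in S$, whereas the rank is $4$ at a general point. Thus $w=3$ or $4$.

Consider the rational map defined by $v$ from $\mathbb{P}(H_0)\cong\mathbb{P}^3$ to $\mathbb{P}(k^S)\cong\mathbb{P}^{w-1}$. The fibre over a point $x$ of weight $w$ lies in the projective space of the kernel of $T(x,\cdot,\cdot)$ in $Y$. By Lemma~\ref{lem:weight} this has dimension at most $4-w$. Since $(w-1)+(4-w)=3$, the map is dominant, and $T(x,\cdot,\cdot)$ has corank $5-w$ for general $x\in k^S$. If $w=3$, this gives an index which is split in $X$. So $w=4$, and dominance proves the claim for $v$. The proof for $u$ is the same.
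\end{proof}

We shift the labels in $X$ and $Z$ so that both hyperplanes are $H_0$. The next step uses the classification of spaces of matrices of rank at most $2$, due to Atkinson \cite{Atk}; see also \cite[Theorem 1.1]{EH}.

\begin{thm}[Atkinson]\label{thm:atk}
Let $\mathcal{M}$ be a vector space of bilinear forms on $k^4\times k^4$, each of rank at most $2$. Then one of the following holds.
\begin{enumerate}
\item All members of $\mathcal{M}$ vanish on $X'\times Z'$, for some subspaces with $\dim X'+\dim Z'=6$.
\item There are linear surjections $A,A':k^4\to k^3$ such that $\mathcal{M}$ consists of the forms $(x,z)\mapsto\det(Ax,a,A'z)$ with $a\in k^3$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:det}
There are linear surjections $A_1,A_2,A_3:H_0\to k^3$ such that
\begin{equation}\label{eq:det}
T(x,y,z)=\det(A_1x,A_2y,A_3z)\qquad\mbox{for all }x,y,z\in H_0 .
\end{equation}
\end{lem}

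\begin{proof}
For $y\in H_0$, let $M(y)$ be the restriction of $T(\cdot,y,\cdot)$ to $H_0\times H_0$. It has $v(y)$ and $u(y)$ in its two kernels. If its general rank were $3$, then, as in Lemma~\ref{lem:degree}, its adjugate would have entries $g\,v_iu_l$ for a nonzero form $g$. This is impossible, as these entries are cubic. So every $M(y)$ has rank at most $2$.

Suppose that case (1) of Theorem~\ref{thm:atk} holds. For $y\in H_0$, the map $x\mapsto T(x,y,\cdot)$ sends $X'$ into the annihilator of $Z'$ in the dual of $Z$. This annihilator has dimension $5-\dim Z'=\dim X'-1$. So $v(y)\in X'$ for general $y$, and $X'=H_0$ by Lemma~\ref{lem:span}. Likewise $Z'=H_0$, which contradicts $\dim X'+\dim Z'=6$. Hence case (2) holds, and this is (\ref{eq:det}).
\end{proof}

The hypotheses of this section and equation (\ref{eq:det}) are symmetric in the three arguments, and from now on we use only these. It remains to compare (\ref{eq:det}) with its conjugates.

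Let $p_m$ span $\ker A_m$, and let $P_m\subseteq\{1,2,3,4\}$ be its support. The form $T(p_1,\cdot,\cdot)$ vanishes on $H_0\times H_0$, so it has rank at most $2$, and similarly for $p_2$ and $p_3$. By Lemma~\ref{lem:weight},
\[ 1\leq|P_m|\leq2 . \]
For $j\neq0$, put $\Pi_m^j=A_m(H_{0j})$. This is $k^3$ if $j\in P_m$, and a plane otherwise. Let $T_j$ be the restriction of $T$ to $H_{0j}\times H_{0j}\times H_{0j}$. Its first radical is
\[ \Rad_1T_j=\{x\in H_{0j}\mid T_j(x,\cdot,\cdot)=0\}, \]
and the other two radicals are defined similarly. Applying $\phi^{-j}$ shows that
\begin{equation}\label{eq:rad}
\dim\Rad_mT_j=\dim\Rad_mT_{-j}.
\end{equation}
If $\Pi,\Pi'\subseteq k^3$ have dimension at least $2$, then the products $a\wedge a'$ with $a\in\Pi$ and $a'\in\Pi'$ span $\bigwedge^2k^3$, unless $\Pi$ and $\Pi'$ are the same plane. Hence
\begin{equation}\label{eq:planes}
\Rad_1T_j=\brac{p_1}\cap H_{0j}\quad\mbox{unless $\Pi_2^j$ and $\Pi_3^j$ are the same plane.}
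\end{equation}

\begin{lem}\label{lem:two}
The following hold, as do their analogues under permutations of the subscripts.
\begin{enumerate}
\item If $j\in P_1$ and $-j\notin P_1$, then $P_2\cup P_3\subseteq\{\pm2j\}$.
\item $|P_1\setminus P_2|\leq1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $p_1\in\Rad_1T_{-j}$, so $\Rad_1T_j\neq0$ by (\ref{eq:rad}). But $p_1\notin H_{0j}$, so $\Pi_2^j$ and $\Pi_3^j$ are the same plane by (\ref{eq:planes}). Now $A_1$ maps $H_{0j}$ bijectively onto $k^3$, and $\Rad_1T_j$ is the preimage of that plane. So it has dimension $2$. By (\ref{eq:rad}) and (\ref{eq:planes}) again, $\Pi_2^{-j}$ and $\Pi_3^{-j}$ are planes too. Thus neither $j$ nor $-j$ lies in $P_2\cup P_3$.

(2) Let $x\in H_0$. The vectors $y\in H_0$ with $A_1x\wedge A_2y=0$ form a space of dimension at least $2$, and for each of them $T(x,y,\cdot)$ vanishes on $H_0$. Imposing one further linear condition, we find a nonzero $y\in H_0$ with $T(x,y,\cdot)=0$. By (\ref{eq:phi}), the same holds with $H_j$ in place of $H_0$.

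Now let $j\in P_1\setminus P_2$, and let $x$ be a general point of $H_{0j}$. As $j$ is not split in $X$, the kernel of $T(x,\cdot,\cdot)$ in $Y$ is a line $\brac{y}$. By the last paragraph $y\in H_{0j}$, and by (\ref{eq:det}) we have $A_1x\wedge A_2y=0$. Here $A_2y$ lies in the plane $\Pi_2^j$, while the general vector $A_1x$ of $k^3$ does not. So $A_2y=0$, and $\brac{y}=\brac{p_2}$. It follows that $T(x,p_2,\cdot)=0$ for all $x\in H_{0j}$.

If there were two such indices $j$, this would hold for all $x\in H_0$. The kernel vector from $X$ to $Y$ would then be constant, a contradiction.
\end{proof}

\begin{lem}\label{lem:P}
After a change of $\sigma$, we have $P_1=P_2=P_3=\{\pm1\}$.
\end{lem}

\begin{proof}
We first show that each $P_m$ is closed under negation. Suppose not, say $j\in P_1$ and $-j\notin P_1$. Then $P_2$ and $P_3$ are nonempty subsets of $\{\pm2j\}$. If $|P_2|=1$, then Lemma~\ref{lem:two}(1), applied to $P_2$, gives $P_3\subseteq\{\pm j\}$, which is false. So $P_2=\{\pm2j\}$. By Lemma~\ref{lem:two}(2), $P_1$ contains an element $j'$ of $P_2$. Then $P_1=\{j,j'\}$ and $-j'\notin P_1$. So $P_2\subseteq\{\pm2j'\}=\{\pm j\}$, which is again false.

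Thus each $P_m$ is $\{\pm1\}$ or $\{\pm2\}$, and the three sets are equal by Lemma~\ref{lem:two}(2).
\end{proof}

\begin{prop}\label{prop:quad}
If all six kernel vectors have degree $2$, then $T$ is isotopic to a twisted Moore form.
\end{prop}

\begin{proof}
The vectors $p_m$ and $\phi^2p_m$ have supports $\{1,4\}$ and $\{1,3\}$. So they are independent and lie in $H_{02}$. By (\ref{eq:det}) and its conjugate on $H_2$, both belong to $\Rad_mT_2$. By (\ref{eq:planes}) and its analogues, $\Pi_1^2$, $\Pi_2^2$ and $\Pi_3^2$ are all the same plane. Hence $T_2=0$.

It follows that $t_{abc}=0$ whenever $\{a,b,c\}$ is contained in a translate of $\{1,3,4\}$. The only subsets of $\Z_5$ of size at most $3$ which are not so contained are the translates of $\{1,2,3\}$. Therefore
\begin{equation}\label{eq:six}
T(x,y,z)=\Tr\Big(\sum t_{abc}\,x^{\sigma^a}y^{\sigma^b}z^{\sigma^c}\Big)
\end{equation}
for $x,y,z\in K$, where the sum is over the permutations $(a,b,c)$ of $(1,2,3)$.

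For $1\leq a\leq4$, the vectors $A_me_a$ are nonzero because $\wt(p_m)=2$. Put $f_a=A_1e_a$. Since $t_{aac}=0$ for all $c$, and $A_3$ is surjective, we have $A_2e_a=r_af_a$ for some $r_a\in k^*$. Similarly $A_3e_a=s_af_a$ with $s_a\in k^*$. So
\begin{equation}\label{eq:t}
t_{abc}=r_b\,s_c\det(f_a,f_b,f_c)\qquad(1\leq a,b,c\leq4).
\end{equation}
As $P_1=\{1,4\}$, both $f_1,f_2,f_3$ and $f_2,f_3,f_4$ are bases of $k^3$. Hence
\[ \frac{r_2}{r_1}=-\frac{t_{123}}{t_{213}}\in K,\qquad
\frac{r_3}{r_2}=-\frac{t_{234}}{t_{324}}=\Big(\frac{r_2}{r_1}\Big)^{\sigma}, \]
and the same conclusions hold for the ratios of $s_1,s_2,s_3$.

Put $\alpha=1$, and define $\beta,\gamma\in K^*$ by $\beta^\sigma=r_2/r_1$ and $\gamma^\sigma=s_2/s_1$. In the notation of Definition~\ref{def:moore} we then have, for $a=1,2,3$,
\[ x^{\sigma^a}=x^{[a]},\qquad r_a\,y^{\sigma^a}=\frac{r_1}{\beta}\,y^{[a]},\qquad s_a\,z^{\sigma^a}=\frac{s_1}{\gamma}\,z^{[a]}. \]
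By (\ref{eq:t}), the sum in (\ref{eq:six}) is a nonzero constant times the determinant with rows $(x^{[a]},y^{[a]},z^{[a]})$, $a=1,2,3$. The constant lies in $K$, because $t_{123}$ does. By Remark~\ref{rk:shift}, $T$ is a twisted Moore form.
\end{proof}

\section{Summing up the cases}

\begin{thm}\label{thm:main}
Let $T$ be a nonsingular trilinear form of dimension five over $\F{q}$. Suppose that $q>139$, or that $T$ is of norm type. Then $T$ is isotopic to the form of a field, to the form of a twisted field, or to a twisted Moore form with $N(\alpha),N(\beta),N(\gamma)$ distinct. These cases are mutually exclusive, and contain $1$, $6(q-2)$ and $2(q-2)(q-3)$ isotopy classes respectively.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:norm} we may assume that $T$ is of norm type. By Lemma~\ref{lem:degree}, one of Propositions~\ref{prop:lin} and \ref{prop:quad} applies. The condition on the norms is Theorem~\ref{thm:nonsing}. The last sentence follows from Lemma~\ref{lem:albert} and Theorem~\ref{thm:iso}.
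\end{proof}

\begin{cor}\label{cor:comm}
Let $q>139$. A commutative semifield of dimension five over $\F{q}$ is isotopic to $K$, or $q$ is odd and it is isotopic to $K$ with the product $x^{q^a}y+xy^{q^a}$, where $a=1$ or $2$.
\end{cor}

\begin{proof}
The isotopy class of its form is fixed when the first two arguments are interchanged. For a twisted Moore form this interchange swaps the two entries of $\nu$, which are distinct. So this case is excluded by Theorem~\ref{thm:iso}.

For $T_c^{a,b}$ the interchange swaps $a$ and $b$, which are also distinct. By Lemma~\ref{lem:albert} we need $b=-a$ and $N(c)^2=1$. So $q$ is odd, and we may take $c=-1$ and $a\in\{1,2\}$. Substituting $y^{q^a}$ for $y$ gives the stated product.
\end{proof}

\section{Final remarks}

\noindent(1) Isotopies are often allowed to be merely additive. For semifields with centre $F$, such an isotopy is semilinear with respect to a single automorphism of $F$ (see \cite{LP}). The classes in this wider sense are therefore the orbits of $\mathrm{Aut}(F)$ on ours. The three families remain distinct, since their supports have sizes $1$, $2$ and $6$. For prime $q$ the two notions coincide.

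\medskip

\noindent(2) The bound $q>139$ is used only in Lemma~\ref{lem:norm}, and we do not claim that it is best possible. Some bound is needed: there are six classes of semifields of order $2^5$ \cite{Knuth}, whereas the formula in Theorem~B would give one.

\medskip

\noindent(3) The classification uses $n=5$ essentially in Lemma~\ref{lem:degree}, which leaves only kernel vectors of degree at most $2$ to consider. We have not settled the larger primes.

\begin{prob}
Let $n\geq7$ be prime, and let $q$ be large in terms of $n$. Is every semifield of dimension $n$ over $\F{q}$ isotopic to a field, a twisted field or a Moore semifield?
\end{prob}

\end{document}
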